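\documentclass[10pt,a4paper,oneside]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Epi}{Epi}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\tame}{\mathrm{tame}}
\newcommand{\wild}{\mathrm{wild}}
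\newcommand{\cala}{\mathcal{A}}
\newcommand{\calb}{\mathcal{B}}
\newcommand{\calc}{\mathcal{C}}
\newcommand{\cald}{\mathcal{D}}
\newcommand{\cale}{\mathcal{E}}
\newcommand{\calf}{\mathcal{F}}
\newcommand{\calg}{\mathcal{G}}
\newcommand{\calh}{\mathcal{H}}
\newcommand{\cali}{\mathcal{I}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\calv}{\mathcal{V}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\wh}[1]{\widehat{#1}}

\title[Profinite rigidity amongst all Artin groups]{Spherical and affine Artin groups are\\ profinitely rigid amongst all Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that if every component of a Coxeter diagram is spherical or affine, then no other Coxeter diagram defines an Artin group with the same finite quotients. More generally, the finite quotients of an arbitrary Artin group determine the number of components of its diagram, and the spherical and affine components up to isomorphism. Along the way we prove that an Artin group is the fundamental group of a smooth quasi-projective variety exactly when it is a direct product of spherical Artin groups, affine Artin groups, and free groups.
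\end{abstract}
\maketitle

\section{Introduction}

A Coxeter diagram $\Gamma$ defines a Coxeter group $W_\Gamma$ and an Artin group $A_\Gamma$. The latter groups go back to Tits \cite{Tits}, and their theory grew out of the work of Brieskorn, Saito, and Deligne \cite{Brieskorn,BS,Deligne} on the \emph{spherical} case, where $W_\Gamma$ is finite. The \emph{affine} case, where $W_\Gamma$ is a Euclidean reflection group, has proved much harder; see for instance \cite{PS}. All diagrams in this article are finite.

The isomorphism problem asks when two diagrams define the same Artin group. Paris \cite{Paris} solved it when both diagrams are spherical. Recently Hughes, Ng, Ragosta, Scherich, and Verberne \cite[Theorem~A]{HNRSV} solved it when each of the two diagrams is spherical or affine. These results leave open whether a diagram of some other kind could define a spherical or affine Artin group. Our first theorem rules this out, and it needs only the finite quotients of the groups. We write $\wh G$ for the profinite completion of $G$.

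\begin{thmA}
Let $\Gamma$ be a Coxeter diagram each of whose components is spherical or affine, and let $\Lambda$ be any Coxeter diagram. The following are equivalent:
\begin{enumerate}
\item $\Gamma\cong\Lambda$;
\item $A_\Gamma\cong A_\Lambda$;
\item $\wh A_\Gamma\cong\wh A_\Lambda$, that is, $A_\Gamma$ and $A_\Lambda$ have the same finite quotients.
\end{enumerate}
\end{thmA}

Some hypothesis on $\Gamma$ is needed, because diagram twists produce distinct diagrams with isomorphic Artin groups \cite{BMMN}. One also cannot replace $A_\Lambda$ by an arbitrary finitely presented residually finite group: Nyberg-Brodda \cite{NB} showed that the braid groups on at least four strands are not profinitely rigid in that class.

\subsection{Profinite rigidity}
The implication from (3) to (1) was proved in \cite[Theorem~D]{HNRSV} when $\Gamma$ and $\Lambda$ are both connected and spherical. Gavazzi, Haladjian, and Paris \cite[Theorem~1.1]{GHP} independently proved it when both are spherical and $\Gamma$ is connected. For right-angled $\Gamma$ and arbitrary $\Lambda$ it is a theorem of Liu \cite{Liu}, building on Kropholler--Wilkes \cite{KW}. To our knowledge it was open for two affine diagrams, and for two disconnected spherical diagrams.

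Theorem~A is a special case of a statement about all Artin groups. Call a diagram \emph{free} if it has at least two vertices and any two of them are joined by an edge labelled $\infty$. Call a connected diagram \emph{tame} if it is spherical, affine, or free, and \emph{wild} otherwise. We write $\Gamma_\tame$ and $\Gamma_\wild$ for the unions of the tame and of the wild components of $\Gamma$.

\begin{thmB}
Let $\Gamma$ and $\Lambda$ be arbitrary Coxeter diagrams with $\wh A_\Gamma\cong\wh A_\Lambda$. Then
\begin{enumerate}
\item $\Gamma$ and $\Lambda$ have the same number of components;
\item $\Gamma_\tame\cong\Lambda_\tame$;
\item $\wh A_{\Gamma_\wild}\cong\wh A_{\Lambda_\wild}$.
\end{enumerate}
\end{thmB}

Together with Liu's theorem, this shows that right-angled components may also be allowed in Theorem~A; see Corollary~\ref{cor:raag}. We do not classify the Artin groups of wild diagrams, and we leave the following open.

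\begin{question}
If $\Gamma$ and $\Lambda$ are wild and $\wh A_\Gamma\cong \wh A_\Lambda$, must $A_\Gamma$ and $A_\Lambda$ be isomorphic?
\end{question}

\subsection{Quasi-projective Artin groups}
A group is \emph{quasi-projective} if it is the fundamental group of a smooth connected complex quasi-projective variety. Serre's problem asks which groups have this property. We recognise tame diagrams by solving this problem for Artin groups, in a form which is visible in the profinite completion.

\begin{thmC}
For a Coxeter diagram $\Gamma$ the following are equivalent:
\begin{enumerate}
\item every component of $\Gamma$ is spherical, affine, or free;
\item $A_\Gamma$ is quasi-projective;
\item $\wh A_\Gamma\cong\wh\pi$ for some quasi-projective group $\pi$.
\end{enumerate}
\end{thmC}

Kapovich and Millson \cite{KM} constructed Artin groups which are not quasi-projective. Dimca, Papadima, and Suciu \cite{DPS} proved the equivalence of (1) and (2) for right-angled Artin groups and raised the general case. Further families were treated by Artal Bartolo, Cogolludo-Agust\'in, and Matei \cite{ACM}, and the even Artin groups by Blasco-Garc\'ia and Cogolludo-Agust\'in \cite{BC}. The last two authors conjectured that every quasi-projective Artin group is the fundamental group of an aspherical smooth quasi-projective variety. This follows from Theorem~C; see Corollary~\ref{cor:aspherical}.

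\subsection{Proof strategy}
We begin with Theorem~C. If $\Gamma$ is wild, then some finite index subgroup of $W_\Gamma$ has an epimorphism $\psi$ onto $\Z$ which vanishes on the centraliser of every standard generator. We find $\psi$ by letting a congruence subgroup act on a tree of walls, following Millson \cite{Millson}, Lubotzky \cite{Lubotzky}, and Margulis--Vinberg \cite{MV}. Weighting the winding numbers around reflection hyperplanes by $\psi$ gives one-parameter families of twisted cocycles on a finite index subgroup of $A_\Gamma$. Two of these families take linearly independent values on a pair of commuting elements. In a quasi-projective group Arapura's theorem \cite{Arapura} forces such families to come from a curve, where this cannot happen. The obstruction is a twisted $p$-adic relative of the isotropy obstruction of \cite{DPS}. Characteristic varieties of finite index subgroups of Artin groups were used earlier in \cite{ACM,BC}.

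The second step deals with direct products. We do not know whether the profinite completion of an irreducible Artin group is directly indecomposable modulo its centre. We prove instead that whenever it is a product of two commuting subgroups, one of them dies in certain explicit quotients. This is enough to pair off the components of $\Gamma$ and $\Lambda$.

Finally we show that paired tame components are isomorphic. As in \cite{HNRSV,GHP}, we combine Kolay's theorem on braid groups \cite{Kolay} with a collapsing argument, and as in \cite{HNRSV} we use element orders and centralisers for the exceptional types. The proof does not rely on the main theorems of those two papers. It uses no computer calculations and does not use the classification of finite simple groups.

\subsection{Paper outline}
Section~\ref{sec:prelims} contains background and notation. In Section~\ref{sec:walls} we construct $\psi$, and in Section~\ref{sec:qp} we prove Theorem~C. In Section~\ref{sec:products} we pair off components, and in Section~\ref{sec:tame} we distinguish the tame ones. Theorems~A and~B are proved in Section~\ref{sec:rigidity}.

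\section{Preliminaries}\label{sec:prelims}

\subsection{Profinite groups}\label{sec:profinite}
Subgroups of profinite groups are closed, and homomorphisms and cocycles on profinite groups are continuous. Two finitely generated groups have isomorphic profinite completions if and only if they have the same finite quotients \cite{DFPR}. We use the same letter for an element of a group and its image in the completion, and likewise for a homomorphism and its completion. A subgroup \emph{dies} in a quotient if its image there is trivial.

A \emph{cocycle} is a map satisfying $c(gh)=c(g)+g\,c(h)$. Suppose a group $U$ acts linearly on a finite abelian group or a finitely generated $\Z_p$-module $E$. A cocycle $U\to E$ amounts to a homomorphism to the profinite group $E\rtimes\Aut(E)$, so it extends uniquely to $\wh U$. In particular, if $U$ is finitely generated and acts through a finite quotient on a finite dimensional rational vector space $V$, then $\dim H^1(U;V)$ depends only on $\wh U$ and its action on $V$.

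\begin{lemma}\label{lem:free}
Let $F$ be a non-abelian free group of finite rank. If $M$ and $N$ are commuting subgroups of $\wh F$ and $MN$ is open, then $M$ or $N$ is trivial.
\end{lemma}
\begin{proof}
The group $MN$ is free profinite of finite rank at least $2$. Such a group has trivial centre, and its non-trivial finitely generated normal subgroups are open \cite[\S\S8.6--8.7]{RZ}. Thus $MN=M\times N$, both factors are finitely generated and normal, and they cannot both be open.
\end{proof}

\begin{lemma}\label{lem:cancel}
If $G$, $H$, and $K$ are finitely generated profinite groups with $G\times H\cong G\times K$, then $H\cong K$.
\end{lemma}
\begin{proof}
This is standard. Let $G[n]$ be the largest quotient of $G$ in the variety generated by $\sym(n)$. It is finite, and $(G\times H)[n]=G[n]\times H[n]$. The Krull--Remak--Schmidt Theorem gives $H[n]\cong K[n]$ for all $n$. So $H$ and $K$ have the same finite quotients, and are isomorphic by \cite[\S3.2]{RZ}.
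\end{proof}

\subsection{Artin groups}\label{sec:artin}
Let $\Gamma$ have vertex set $S$ and labels $m_{st}\in\{2,3,\dots,\infty\}$, where $m_{st}=2$ means that $s$ and $t$ are not adjacent. The group $A=A_\Gamma$ is generated by $S$, subject to the \emph{Artin relations} $sts\cdots=tst\cdots$ of length $m_{st}$ for $m_{st}<\infty$. Adding the relations $s^2=1$ gives $W=W_\Gamma$. Let $P$ be the kernel of $A\to W$, and let $R\subset W$ be the set of reflections, on which $W$ acts by conjugation. Subdiagrams are always induced.

We name the connected spherical and affine diagrams by calligraphic letters, with the usual indexing \cite{Humphreys}. The diagrams $\cali_2(m)$ with $3\leq m<\infty$ are \emph{dihedral}; they include $\cala_2$ and $\calb_2$. From now on we count $\wt\cala_1$ as free and not as affine. If $\Gamma$ is connected and affine, then $W=L\rtimes W_0$, where $L$ is the translation lattice and the finite Weyl group $W_0$ acts faithfully and absolutely irreducibly on $L\otimes\QQ$.

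Let $\Z[R]$ be the permutation module with basis $(e_r)_{r\in R}$. The assignment $s\mapsto(e_s,s)$ defines a homomorphism $A\to\Z[R]\rtimes W$, compare \cite{Tits}. Indeed, both sides of the Artin relation between $s$ and $t$ have first coordinate $\sum_{r\in R\cap\langle s,t\rangle}e_r$. We obtain a cocycle
\[\kappa\colon A\to\Z[R],\qquad \kappa(g)=\sum_{r\in R}\kappa_r(g)e_r.\]
Its composition with $\Z[R]\to\Z[R/W]$ is the abelianisation map of $A$. If $m=m_{st}$ is finite, then $(st)^m$ is an element of $P$ commuting with $s$ and $t$, and
\begin{equation}\label{eq:kappa}
\kappa(s^2)=2e_s,\qquad \kappa\big((st)^m\big)=2\sum_{r\in R\cap\langle s,t\rangle}e_r.
\end{equation}

Suppose $\Gamma$ is spherical or affine, and let $\Omega$ be the complement of the complexified reflection hyperplanes. Then $P=\pi_1(\Omega)$ and $A=\pi_1(\Omega/W)$ \cite{Brieskorn,vdL}. On $P$ the function $\frac12\kappa_r$ is the winding number around the hyperplane of $r$, so $\frac12\kappa$ induces an isomorphism of $W$-modules $P^\ab\cong\Z[R]$.

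\begin{lemma}\label{lem:H1}
Let $\Gamma$ be connected and affine, and let $W$ act through a finite quotient on a finite dimensional rational vector space $V$. Then
\[\dim H^1(A;V)=\dim\Hom_W(L,V)+\sum_{[r]\in R/W}\dim V^{C_W(r)}.\]
\end{lemma}
\begin{proof}
We have an exact sequence $0\to H^1(W;V)\to H^1(A;V)\to\Hom_W(\Z[R],V)$. The last map is onto, since $f$ is the image of the cocycle $\frac12 f\circ\kappa$. Its target is $\bigoplus_{[r]}V^{C_W(r)}$. If $k\geq1$ is such that $kL$ acts trivially on $V$, then $H^1(W;V)=\Hom_W(kL,V)$ because $W/kL$ is finite.
\end{proof}

\subsection{Two test quotients}
Let $\Gamma$ be connected with at least two vertices. If $\Gamma$ is spherical, let $\Delta\in A$ be the Garside element, so that $\kappa(\Delta)=\sum_{r\in R}e_r$. Put $z=\Delta$ if $-1\in W$ and $z=\Delta^2$ otherwise. Then $z$ is central in $A$, and its image generates $Z(W)$ \cite{BS,Deligne}. If $\Gamma$ is not spherical, put $z=1$. Define
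\[
X_\Gamma=(A/\langle z\rangle)^\ab,\qquad
Y_\Gamma=\begin{cases}
A/\langle z\rangle&\text{if $\Gamma$ is dihedral or free,}\\
W/Z(W)&\text{for all other tame $\Gamma$,}\\
1&\text{if $\Gamma$ is wild.}
\end{cases}
\]
The group $X_\Gamma$ is never trivial. For tame $\Gamma$ it is read off from the sizes of the conjugacy classes of reflections, and is given in Table~\ref{tab:X}.

\begin{table}[ht]
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|l||l|l|}
\hline
$\Gamma$ & $X_\Gamma$ & $\Gamma$ & $X_\Gamma$\\ \hline\hline
$\cali_2(m)$, $m$ odd & $\Z/2m$ & $\cali_2(2k)$, $k\geq2$ & $\Z\oplus\Z/k$\\
$\cala_{n-1}$, $n\geq4$ & $\Z/n(n-1)$ & $\calb_n$, $n\geq3$ & $\Z\oplus\Z/n$\\
$\cald_n$, $n\geq4$ even & $\Z/n(n-1)$ & $\calf_4$ & $\Z\oplus\Z/12$\\
$\cald_n$, $n\geq5$ odd & $\Z/2n(n-1)$ & $\wt\cala_n$, $\wt\cald_n$, $\wt\cale_n$ & $\Z$\\
$\cale_6$, $\cale_7$, $\cale_8$ & $\Z/72$, $\Z/63$, $\Z/120$ & $\wt\calb_n$, $\wt\calf_4$, $\wt\calg_2$ & $\Z^2$\\
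$\calh_3$ & $\Z/15$ & $\wt\calc_n$ & $\Z^3$\\
$\calh_4$ & $\Z/60$ & free, $n$ vertices & $\Z^n$\\ \hline
\end{tabular}
\smallskip
\caption{The group $X_\Gamma$ for tame $\Gamma$.}\label{tab:X}
\end{table}

\subsection{Characteristic varieties}
Quasi-projective groups are finitely presented, and the class is closed under direct products and finite index subgroups. For a finitely presented group $\pi$, the set
\[\calv(\pi)=\{\chi\in\Hom(\pi,\CC^\times) : H^1(\pi;\CC_\chi)\neq0\}\]
is Zariski closed in the algebraic group $\Hom(\pi,\CC^\times)$.

\begin{thm}[{Arapura \cite[\S V.1]{Arapura}, see also \cite[\S7]{DPS}}]\label{thm:arapura}
Let $\pi$ be quasi-projective, and let $\calv_0$ be a positive dimensional irreducible component of $\calv(\pi)$ containing the trivial character. Then there is an epimorphism $f\colon\pi\to\Sigma$, where $\Sigma$ is the fundamental group of a smooth complex curve of negative Euler characteristic, such that $\calv_0=f^*\Hom(\Sigma,\CC^\times)$. Moreover, $f^*\colon H^1(\Sigma;\CC_\chi)\to H^1(\pi;\CC_{\chi\circ f})$ is an isomorphism for all but finitely many $\chi$.
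\end{thm}

\section{Walls in wild Coxeter groups}\label{sec:walls}

Throughout this section $\Gamma$ is wild. Let $V=\RR^S$ be the geometric representation of $W$, with simple roots $\alpha_s$ and invariant form $B$, normalised so that $B(\alpha_s,\alpha_s)=2$ and $B(\alpha_s,\alpha_t)=-2\cos(\pi/m_{st})$. We write $r_\alpha$ for the reflection in a root $\alpha$. Let
\[J=\{B(\alpha,\beta) : \alpha,\beta\text{ are roots and }r_\alpha r_\beta\text{ has finite order}\}.\]
If $r_\alpha r_\beta$ has finite order $d$, then $B(\alpha,\beta)=2\cos(k\pi/d)$ for some integer $k$, and this equals $2$ only when $\alpha=\beta$. Since $W$ is virtually torsion-free, $d$ is bounded. So $J$ is a finite set, and it contains $2$.

The next lemma is a weak form of the Zariski density theorem of Benoist--de la Harpe \cite{BH}. We include a direct proof.

\begin{lemma}\label{lem:root}
There is a root $\beta$ with infinite $W$-orbit such that $B(\beta,\alpha_s)\notin J$ for every $s\in S$.
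\end{lemma}
\begin{proof}
Let $\overline V$ be the quotient of $V$ by the radical of $B$. It is an irreducible $W$-module \cite[\S6.3]{Humphreys}. As $W$ acts faithfully on $V$ and trivially on the radical, the kernel of its action on $\overline V$ is abelian. An infinite irreducible Coxeter group which is not Euclidean has a finite index subgroup with a non-abelian free quotient \cite{MV}. Hence no finite index subgroup of $W$ acts on $\overline V$ through an abelian group.

Let $W^\circ$ be the identity component of $W\leq\GL(V)$ in the Zariski topology. It is normal of finite index, and irreducible as a topological space. We claim that $\overline V$ is an irreducible $W^\circ$-module. If not, choose an irreducible $W^\circ$-submodule $V_1\neq \overline V$ and $s\in S$ with $sV_1\neq V_1$. Then $sV_1\cap V_1=0$, so $V_1$ meets the fixed hyperplane of $s$ trivially and is a line. The $W$-translates of $V_1$ span $\overline V$, so $W^\circ$ acts through an abelian group, a contradiction. For the same reason $\dim\overline V>1$.

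Fix a root $\beta_0$. It follows that the vectors $w\beta_0-\beta_0$ with $w\in W^\circ$ span $\overline V$. So for each $s$ the regular function $w\mapsto B(w\beta_0,\alpha_s)$ is non-constant on $W^\circ$. Since $W^\circ$ is not a finite union of proper closed subsets, each of these functions takes infinitely many values, and at some $w$ they all take values outside $J$. Put $\beta=w\beta_0$.
\end{proof}

We will use the following standard facts about the Davis complex of $W$ \cite{Davis}. The fixed set $H_\alpha$ of $r_\alpha$ is called a \emph{wall}. It is connected, and its complement has two components, which correspond equivariantly to the roots $\pm\alpha$. The walls form a locally finite family, and $H_\alpha$ meets $H_\beta$ if and only if $r_\alpha r_\beta$ has finite order. A family of pairwise disjoint walls has a dual tree, with an edge for each wall and a vertex for each complementary region.

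\begin{prop}\label{prop:psi}
There are a torsion-free normal subgroup $W'$ of finite index in $W$ and an epimorphism $\psi\colon W'\to\Z$ which vanishes on $C_{W'}(s)$ for every $s\in S$.
\end{prop}
\begin{proof}
Let $\calo$ be the ring generated by the algebraic integers $B(\alpha_s,\alpha_t)$. It is a free abelian group of finite rank, and $W$ preserves $\calo^S$. For $q\geq1$ let $W(q)$ be the kernel of the action of $W$ on $(\calo/q\calo)^S$. Take $\beta$ as in Lemma~\ref{lem:root}. Choose $q$ so that reduction modulo $q$ is injective on the finite set $J\cup\{B(\beta,\alpha_s): s\in S\}$. Let $W_1\leq W(q)$ be torsion-free, and normal of finite index in $W$.

Let $w\in W_1$. Since $B(w\beta,\alpha_s)\equiv B(\beta,\alpha_s)$ modulo $q$, we have $B(w\beta,\alpha_s)\notin J$. Thus
\begin{equation}\label{eq:disjoint}
wH_\beta\cap H_{\alpha_s}=\emptyset\qquad\text{for all }w\in W_1,\ s\in S.
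\end{equation}
Also $B(w\beta,\beta)\equiv2$. So if $wH_\beta$ meets $H_\beta$, then $B(w\beta,\beta)=2$ and $w\beta=\beta$. Hence the distinct walls in the $W_1$-orbit of $H_\beta$ are pairwise disjoint, and $W_1$ acts without inversions on their dual tree $T$. The group $W_1\langle r_\beta\rangle$ also acts on $T$. It is transitive on edges and $r_\beta$ inverts an edge, so it is transitive on vertices.

As the orbit of $\beta$ is infinite, there are $w_1\in W_1$ and $q'\geq1$ with $w_1\beta\not\equiv\beta$ modulo $q'$. Put $W'=W_1\cap W(q')$. The walls $H_\beta$ and $w_1H_\beta$ lie in different $W'$-orbits, since $w_1H_\beta=w'H_\beta$ with $w'\in W'$ would give $w_1\beta=w'\beta\equiv\beta$ modulo $q'$. So $W'\backslash T$ is a finite connected vertex-transitive graph with at least two edges, and is therefore not a tree. By Bass--Serre theory there is an epimorphism $\psi\colon W'\to\Z$ which kills every vertex stabiliser.

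Finally, $C_{W'}(s)$ preserves the connected set $H_{\alpha_s}$, which lies in one complementary region by \eqref{eq:disjoint}. So $C_{W'}(s)$ fixes a vertex of $T$.
\end{proof}

\section{Quasi-projective Artin groups}\label{sec:qp}

In this section we prove Theorem~C.

\subsection{A profinite obstruction}
Let $K$ be a profinite group and $\psi\colon K\to\wh\Z$ a homomorphism. If $a$ is a unit in the ring of integers of a finite extension of $\QQ_p$, then $g\mapsto a^{\psi(g)}$ is a character of $K$. An \emph{$a^\psi$-cocycle} is a map satisfying $c(gh)=c(g)+a^{\psi(g)}c(h)$.

\begin{defn}\label{def:obstructed}
A profinite group $K$ is \emph{obstructed} if there are a homomorphism $\psi\colon K\to\wh\Z$ with open image and commuting elements $x,y\in\ker\psi$ with the following property: for every $a\in1+3\Z_3$ there are $a^\psi$-cocycles $c,c'\colon K\to\Z_3$ such that
\[c(x)c'(y)\neq c(y)c'(x).\]
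\end{defn}

The prime $3$ is used only because the group $1+3\Z_3$ is torsion-free.

\begin{prop}\label{prop:obstruction}
If $\pi$ is quasi-projective, then no open subgroup of $\wh\pi$ is obstructed.
\end{prop}
\begin{proof}
An open subgroup is the completion of a finite index subgroup of $\pi$. So we may suppose for a contradiction that $\wh\pi$ itself is obstructed. Fix an embedding of fields $\QQ_3\to\CC$. For $a\in1+3\Z_3$ let $\chi_a$ be the restriction of $a^\psi$ to $\pi$. Since $\psi$ has open image and $\pi$ is dense, $a\mapsto\chi_a$ is an injective homomorphism to $\Hom(\pi,\CC^\times)$.

An $a^\psi$-cocycle which is a coboundary on $\pi$ is a coboundary on $\wh\pi$ by continuity, and so vanishes on $\ker\psi$. Hence every $\chi_a$ lies in $\calv(\pi)$. The Zariski closure of the set of all $\chi_a$ is thus an algebraic subgroup contained in $\calv(\pi)$. Its identity component has finite index in it, and so contains infinitely many $\chi_a$. Apply Theorem~\ref{thm:arapura} to a component of $\calv(\pi)$ containing this identity component. We obtain $f\colon\pi\to\Sigma$ and some $a\neq1$ such that $\chi_a=\chi\circ f$ for a character $\chi$ of $\Sigma$, and such that $f^*$ is an isomorphism on first cohomology twisted by $\chi$. As $\chi$ takes values in $1+3\Z_3$, this holds over $\QQ_3$ as well as over $\CC$.

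Let $c$ and $c'$ be the cocycles which Definition~\ref{def:obstructed} provides for this $a$. Coboundaries factor through $f$, so the restrictions of $c$ and $c'$ to $\pi$ factor through $f$. We regard them as cocycles on $\Sigma$.

The group $\Sigma$ is free or a closed orientable surface group, and $\chi^2\neq1$. Hence $H^2(\Sigma;(\QQ_3)_{\chi^2})=0$, by Poincar\'e duality in the second case. So the cup product of $c$ and $c'$ is a coboundary: there is $e\colon\Sigma\to\QQ_3$ with
\[e(gh)=e(g)+\chi(g)^2e(h)+\chi(g)c(g)c'(h).\]
This says that
\[g\longmapsto\begin{pmatrix}\chi(g)^2&\chi(g)c(g)&e(g)\\0&\chi(g)&c'(g)\\0&0&1\end{pmatrix}\]
is a homomorphism. After multiplying $c$ and $e$ by a power of $3$, we may assume that $e$ is integral on a finite generating set. The homomorphism then takes values in $\GL_3(\Z_3)$, so its composition with $f$ extends to $\wh\pi$. By continuity, the entries other than the top right one are given on all of $\wh\pi$ by the same expressions in $a^\psi$, $c$, and $c'$. The images of $x$ and $y$ are therefore commuting unitriangular matrices. This means that $c(x)c'(y)=c(y)c'(x)$, a contradiction.
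\end{proof}

\subsection{Cocycles on wild Artin groups}\label{sec:cocycles}
Let $\Gamma$ be wild, and take $W'$ and $\psi$ from Proposition~\ref{prop:psi}. Let $U$ be the preimage of $W'$ in $A$, and regard $\psi$ as a homomorphism on $U$. For $s\in S$ define an additive map $\lambda_s\colon\Z[R]\to\Z[u^{\pm1}]$ by
\[\lambda_s(e_r)=\begin{cases}u^{\psi(w)}&\text{if }r=wsw^{-1}\text{ with }w\in W',\\0&\text{if $r$ is not $W'$-conjugate to $s$.}\end{cases}\]
This is well defined because $\psi$ vanishes on $C_{W'}(s)$, and $\lambda_s(wv)=u^{\psi(w)}\lambda_s(v)$ for $w\in W'$. So $\lambda_s\circ\kappa$ is a cocycle on $U$. Substituting for $u$ a unit $a$ in the ring of integers of a finite extension of $\QQ_p$, we obtain an $a^\psi$-cocycle $c_{s,a}$ on $\wh U$.

Since $\Gamma$ is not free, there are distinct $s,t\in S$ with $m=m_{st}$ finite. Put $x=s^2$ and $y=(st)^m$. These are commuting elements of $P\leq\ker\psi$. The finite group $\langle s,t\rangle\leq W$ embeds in $W/W'$, so no two of its reflections are $W'$-conjugate. By \eqref{eq:kappa}, for every $a$ we have
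\begin{equation}\label{eq:values}
c_{s,a}(x)=2,\qquad c_{t,a}(x)=0,\qquad c_{t,a}(y)=2.
\end{equation}
Taking $c=c_{s,a}$ and $c'=c_{t,a}$ proves the following.

\begin{lemma}\label{lem:obstructed}
The open subgroup $\wh U$ of $\wh A$ is obstructed. \qed
\end{lemma}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem~C]
It suffices to prove that (1) implies (2) for connected $\Gamma$. A free group is the fundamental group of a punctured affine line. In the spherical case $\Omega/W$ is the quotient of a smooth affine variety by a free action of a finite group. In the affine case $\Omega/L$ is the complement of finitely many hypersurfaces in the algebraic torus $L\otimes\CC^\times$, and $\Omega/W$ is its quotient by a free action of $W_0$.

Clearly (2) implies (3). If $\Gamma$ has a wild component, then the product of its subgroup $\wh U$ with the other factors of $\wh A_\Gamma$ is open, and is obstructed by Lemma~\ref{lem:obstructed}. So (3) fails by Proposition~\ref{prop:obstruction}.
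\end{proof}

The varieties used above are aspherical, by Deligne \cite{Deligne} in the spherical case and Paolini--Salvetti \cite{PS} in the affine case. This proves \cite[Conjecture~1]{BC}.

\begin{corollary}\label{cor:aspherical}
Every quasi-projective Artin group is the fundamental group of an aspherical smooth quasi-projective variety. \qed
\end{corollary}

\section{Products}\label{sec:products}

In this section we show that an isomorphism of profinite completions pairs off the components of the two diagrams.

\subsection{Commuting subgroups}
We treat the wild case first, since there we need a more precise statement. Note that if a profinite group is the product of commuting subgroups $M$ and $N$, then both are normal, and $(M\cap K)(N\cap K)$ is open for every open subgroup $K$.

\begin{lemma}\label{lem:wildsplit}
Let $\Gamma$ be wild, and keep the notation of Section~\ref{sec:cocycles}. Suppose $\wh A=MN$ with $M$ and $N$ commuting subgroups. After possibly exchanging $M$ and $N$, the following hold:
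\begin{enumerate}
\item $\psi$ and all $c_{s,a}$ with $s\in S$ and $a\in1+3\Z_3$ vanish on $N\cap\wh U$;
\item $N$ dies in $\wh X_\Gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $M_0=M\cap\wh U$ and $N_0=N\cap\wh U$. Each cocycle $c_{s,a}$ defines an affine action $g\cdot v=a^{\psi(g)}v+c_{s,a}(g)$ of $\wh U$ on the field $\QQ_p(a)$.

Suppose that $\psi(g)$ and $\psi(h)$ are non-zero for some $g\in M_0$ and $h\in N_0$. Choose a positive integer $k$ dividing neither, and let $a$ be a primitive $k$th root of unity. Then $g$ and $h$ each have a unique fixed point. That of $g$ is fixed by $N_0$, so it is also that of $h$, and so it is fixed by $M_0$. But the open subgroup $M_0N_0$ contains a positive power of $s^2$, which acts as a non-trivial translation. This is a contradiction. So we may assume that $\psi(N_0)=0$.

Now $\psi(M_0)$ is open, so $\psi(g)$ is a positive integer for some $g\in M_0$. Let $p$ be any prime and let $a\in\Z_p^\times$ have infinite order. Then $g$ has a unique fixed point. The group $N_0$ fixes it and acts by translations, so $c_{s,a}(N_0)=0$. Since $c_{s,a}\equiv c_{s,1}$ modulo $a-1$, letting $a$ tend to $1$ gives $c_{s,1}(N_0)=0$ too. This proves (1).

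The cocycle $\kappa$ induces a homomorphism $\wh U\to\Z_p[R/W']$, which is equivariant for conjugation by $\wh A$. Its coordinate at the class of $s$ is $c_{s,1}$. As $N_0$ is normal in $\wh A$ and every reflection is conjugate into $S$, this homomorphism kills $N_0$. So $N_0$ dies in $\Z_p[R/W]$ for all $p$, and hence in $\wh X_\Gamma=\wh\Z[R/W]$. This group is torsion-free and $N_0$ has finite index in $N$, which proves (2).
\end{proof}

\begin{prop}\label{prop:split}
Let $\Gamma$ be connected with at least two vertices. If $\wh A=MN$ with $M$ and $N$ commuting subgroups, then one of $M$ and $N$ dies in $\wh X_\Gamma\times\wh Y_\Gamma$.
\end{prop}
\begin{proof}
The wild case is Lemma~\ref{lem:wildsplit} and the free case is Lemma~\ref{lem:free}.

\smallskip\noindent\emph{The affine case.}
Let $\overline M$ and $\overline N$ be the images in $\wh Y_\Gamma=\wh W=\wh L\rtimes W_0$. Their intersections with $\wh L$ generate an open subgroup. Fix a prime $p$. We may assume that $\overline M\cap\wh L$ has non-zero image in $L\otimes\QQ_p$. This image is $W_0$-invariant, so it spans, and therefore $\overline N$ acts trivially on $L\otimes\QQ_p$. Thus $\overline N\leq\wh L$. Then $\overline M$ maps onto $W_0$, and so $\overline N\leq\wh L^{W_0}=0$.

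Let $k\geq1$, and let $\overline\kappa\colon\wh A\to(\Z/k)[R/kL]$ be the cocycle induced by $\kappa$. The group $N$ acts trivially on this module. So for $g\in M$ and $h\in N$, the equation $\overline\kappa(gh)=\overline\kappa(hg)$ reads $g\,\overline\kappa(h)=\overline\kappa(h)$. As $M$ maps onto $\wh W$, the vector $\overline\kappa(h)$ is $W$-invariant. For each reflection $r$ we have $L/C_L(r)\cong\Z$, so every $L$-orbit in $R/kL$ has exactly $k$ elements. Hence $\overline\kappa(h)$ maps to zero in $(\Z/k)[R/W]=X_\Gamma/kX_\Gamma$. Since $k$ was arbitrary, $N$ dies in $\wh X_\Gamma$.

\smallskip\noindent\emph{The spherical case.}
Enlarging $M$ and $N$, we may assume that both contain $z$. Put $M_0=M\cap\wh P$ and $N_0=N\cap\wh P$. Let $\{s,t\}$ be an edge of $\Gamma$. The ratio of the linear forms defining the hyperplanes of $s$ and $t$ maps $\Omega$ to the complement of $m_{st}$ points in $\CC P^1$. It induces an epimorphism $\rho_{st}$ from $P$ onto a free group of rank $m_{st}-1\geq2$. The winding number of this ratio is $\frac12(\kappa_s-\kappa_t)$, so $\kappa_s-\kappa_t$ factors through $\rho_{st}$. By Lemma~\ref{lem:free}, $\rho_{st}$ kills $M_0$ or $N_0$.

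Suppose it kills $N_0$, and let $h\in N$ have image $w\in W$. The homomorphism $\kappa_s-\kappa_t\colon\wh P\to\wh\Z$ agrees with its conjugate by $h$ on $M_0$, and both vanish on $N_0$. As $M_0N_0$ is open and $\wh\Z$ is torsion-free, they are equal. That is,
\[\kappa_{w^{-1}sw}-\kappa_{w^{-1}tw}=\kappa_s-\kappa_t\quad\text{on }P.\]
The $\kappa_r$ are linearly independent on $P$, so the image of $N$ in $W$ centralises $s$ and $t$. The same holds for $M$ if $\rho_{st}$ kills $M_0$.

No element of $S$ is central in $W$. So it is impossible that $M_0$ is killed at one edge and $N_0$ at an edge meeting it. Since $\Gamma$ is connected, we may assume that $N_0$ is killed at every edge. Then $N$ maps into $Z(W)$. So $N$ dies in $W/Z(W)$, it is topologically generated by $N_0$ and $z$, and $M$ maps onto $W$.

Let $h\in N_0$. The vector $\kappa(h)\in2\wh\Z[R]$ is $W$-invariant because $M$ centralises $h$, and $\kappa_s(h)=\kappa_t(h)$ for every edge $\{s,t\}$. Hence $\kappa(h)$ is a $\wh\Z$-multiple of $2\sum_re_r=\kappa(\Delta^2)$. It follows that $N$ dies in $\wh X_\Gamma$. Finally, if $\Gamma$ is dihedral, then $\ker\rho_{st}=\langle\Delta^2\rangle$. So $N$ lies in the closure of $\langle z\rangle$, and dies in $\wh Y_\Gamma$ in this case too.
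\end{proof}

\subsection{Pairing the components}
The next definition records what we can show about a pair of corresponding components.

\begin{defn}\label{def:similar}
Two connected diagrams $\Gamma$ and $\Lambda$, each with at least two vertices, are \emph{similar} if the following hold.
\begin{enumerate}
\item[(S1)] $X_\Gamma\cong X_\Lambda$.
\item[(S2)] Every finite quotient of $Y_\Gamma$ is a quotient of $A_\Lambda$, and every finite quotient of $Y_\Lambda$ is a quotient of $A_\Gamma$.
\item[(S3)] Let $Q$ be a finite group which is centreless, directly indecomposable, and not perfect. Then there is a bijection $\Epi(A_\Gamma,Q)\to\Epi(A_\Lambda,Q)$ which preserves $\dim H^1(-;V)$ for every finite dimensional $\QQ Q$-module $V$ with $V^Q=0$.
\end{enumerate}
\end{defn}

\begin{prop}\label{prop:pairing}
Let $\Gamma$ and $\Lambda$ be Coxeter diagrams with $\wh A_\Gamma\cong\wh A_\Lambda$. Then they have the same number of isolated vertices. There is a bijection between their remaining components such that corresponding components are similar, and are either both tame or both wild.
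\end{prop}
\begin{proof}
Let $\Gamma_0$ be the set of isolated vertices of $\Gamma$, let $\Gamma_1,\Gamma_2,\dots$ be the other components, and put $G_i=\wh A_{\Gamma_i}$. Define $\Lambda_j$ and $H_j=\wh A_{\Lambda_j}$ likewise. We identify the two completions, so that
\[G=\prod_{i\geq0}G_i=\prod_{j\geq0}H_j.\]
Write $H_j^c=\prod_{k\neq j}H_k$. For $i,j\geq1$ let $\xi_i\colon G\to\wh X_{\Gamma_i}$ and $\eta_j\colon G\to\wh X_{\Lambda_j}$ be the natural epimorphisms.

\smallskip\noindent\emph{The bijection.}
Fix $i\geq1$. As $\xi_i$ is non-trivial, it is non-trivial on some $H_j$. Let $M$ and $N$ be the projections of $H_j$ and $H_j^c$ to $G_i$. By Proposition~\ref{prop:split}, $N$ dies in $\wh X_{\Gamma_i}\times\wh Y_{\Gamma_i}$. So $j=\sigma(i)$ is unique, and both $\xi_i$ and $G\to\wh Y_{\Gamma_i}$ factor through $H_j$. Applying Proposition~\ref{prop:split} to the subgroups $G_i$ and $Z(G_i)$ shows that $\xi_i$ kills $Z(G)$. Hence $j\neq0$, and $\xi_i$ factors through $\eta_j$.

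Symmetrically, each $\eta_j$ factors through some $\xi_{\tau(j)}$. Then $\xi_i$ factors through $\xi_{\tau\sigma(i)}$, which forces $\tau\sigma(i)=i$. In the same way $\sigma\tau(j)=j$. So $\sigma$ is a bijection and $\ker\xi_i=\ker\eta_{\sigma(i)}$. This proves (S1) and (S2). For the rest of the proof let $j=\sigma(i)$.

\smallskip\noindent\emph{Isolated vertices.}
By (S1), $\Gamma_i$ is spherical if and only if $\Lambda_j$ is, since this is the case exactly when $X_{\Gamma_i}$ has torsion. So $A_{\Gamma_i}$ and $A_{\Lambda_j}$ have the same first Betti number. The same is true of $A_\Gamma$ and $A_\Lambda$, and therefore $|\Gamma_0|=|\Lambda_0|$.

\smallskip\noindent\emph{Condition \textup{(S3)}.}
Since $Q$ is centreless and directly indecomposable, an epimorphism $\varphi\colon G\to Q$ factors through exactly one $G_k$ and exactly one $H_l$. Suppose $k=i$. As $\varphi$ kills $Z(G)$, the non-trivial map $G\to Q^\ab$ factors through $\xi_i$, and hence through $H_j$. So $l=j$. By symmetry, $\Epi(A_{\Gamma_i},Q)$ and $\Epi(A_{\Lambda_j},Q)$ are identified with the same subset of $\Epi(G,Q)$. For $\varphi$ in this subset and $V^Q=0$, the K\"unneth formula and Section~\ref{sec:profinite} give
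\[\dim H^1(A_{\Gamma_i};V)=\dim H^1(A_\Gamma;V)=\dim H^1(A_\Lambda;V)=\dim H^1(A_{\Lambda_j};V).\]

\smallskip\noindent\emph{Wildness.}
Suppose $\Gamma_i$ is wild, and take $U$, $s$, $t$, $x$, and $y$ as in Section~\ref{sec:cocycles}. Pull $\psi$, $c_{s,a}$, and $c_{t,a}$ back to the preimage of $\wh U$ in $G$. Let $K$ and $K'$ be the intersections of this preimage with $H_j$ and $H_j^c$. Since $M$ does not die in $\wh X_{\Gamma_i}$, Lemma~\ref{lem:wildsplit} shows that $\psi$, $c_{s,a}$, and $c_{t,a}$ vanish on $K'$ for $a\in1+3\Z_3$. The subgroup $K\times K'$ is open, so $\psi(K)$ is open, and $x^d,y^d\in K\times K'$ for some $d\geq1$. The projections $x_1$ and $y_1$ of these elements to $K$ commute and lie in $\ker\psi$. By \eqref{eq:values} we have $c_{s,a}(x_1)=c_{t,a}(y_1)=2d$ and $c_{t,a}(x_1)=0$. So the open subgroup $K$ of $H_j$ is obstructed. By Proposition~\ref{prop:obstruction} and Theorem~C, $\Lambda_j$ is wild. The converse follows by symmetry.
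\end{proof}

\section{Distinguishing tame diagrams}\label{sec:tame}

In this section we prove that similar tame diagrams are isomorphic.

\subsection{Collapsing}
We rely on the following theorem about the $n$-strand braid group $A_{\cala_{n-1}}$.

\begin{thm}[{Kolay \cite[Theorem~1]{Kolay}}]\label{thm:kolay}
Let $n\geq5$. A non-cyclic finite quotient of $A_{\cala_{n-1}}$ has order at least $n!$. If equality holds, then the quotient is $\sym(n)$, and the quotient map is the standard one followed by an automorphism.
\end{thm}

We say that the following diagrams are \emph{classical of degree $n$}:
\[\cala_{n-1},\ \cald_n,\ \wt\cald_n\quad(n\geq4),\qquad\qquad \calb_n,\ \wt\cala_{n-1},\ \wt\calb_n,\ \wt\calc_n\quad(n\geq3).\]
Such a diagram $\Gamma$ contains $\cala_{n-1}$, and $Y_\Gamma$ maps onto $\sym(n)$.

\begin{lemma}\label{lem:collapse}
Let $\Gamma$ be classical of degree at least $5$, or one of $\wt\cale_6$, $\wt\cale_7$, and $\wt\cale_8$. Let $\varphi\colon A_\Gamma\to Q$ be an epimorphism onto a non-abelian finite group.
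\begin{enumerate}
\item The ends of an edge labelled $3$ have distinct images.
\item For $k\geq5$, every subdiagram $\cala_{k-1}$ generates a subgroup of $Q$ of order at least $k!$.
\item If $\Gamma$ contains $\cala_{p-1}$ for a prime $p\geq5$, then $p$ divides $|Q|$. If $\Gamma$ contains $\cala_4\sqcup\cala_4$, then $25$ divides $|Q|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Two commuting elements which satisfy the Artin relation of length $3$ are equal. As $\Gamma$ has no triangles, if $\varphi$ identifies the ends of one edge labelled $3$, then it does so for every adjacent edge labelled $3$, and hence for all of them. At most two generators lie on no such edge. They commute with each other, and each commutes with one of the identified generators. So $Q$ would be abelian. This proves (1), and (2) follows from Theorem~\ref{thm:kolay}.

Let $Q_1$ be the subgroup generated by a subdiagram $\cala_{p-1}$, with consecutive vertices $s_1,\dots,s_{p-1}$. The element $s_1\cdots s_{p-1}$ conjugates $s_1$ to $s_2$, and its $p$th power is central in the braid group. By (1) it has order $p$ in $Q_1/Z(Q_1)$. If $Q_1$ and $Q_2$ are commuting subgroups, then $Q_1Q_2$ maps onto $Q_1/Z(Q_1)\times Q_2/Z(Q_2)$. This proves (3).
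\end{proof}

\begin{corollary}\label{cor:degree}
Let $\Gamma$ be classical of degree $n\geq5$, and let $\Lambda$ be similar to $\Gamma$. Then $Y_\Lambda$ has no non-abelian quotient of order less than $n!$. If $\Lambda$ is classical, then it has degree $n$.
\end{corollary}
\begin{proof}
The first claim follows from (S2) and Lemma~\ref{lem:collapse}(2). It shows that a classical $\Lambda$ has degree at least $n$, and we get equality by exchanging $\Gamma$ and $\Lambda$.
\end{proof}

\subsection{Small diagrams}
Write $e_n(\Gamma)=|\Epi(A_\Gamma,\sym(n))|$. Let $h(\Gamma)$ be the maximum of $\dim H^1(A_\Gamma;V)$ over all epimorphisms $A_\Gamma\to\sym(3)$, where $V$ is the two dimensional irreducible rational representation of $\sym(3)$. By (S3), similar diagrams have the same $e_3$, $e_4$, and $h$.

\begin{lemma}\label{lem:bipartite}
We have $e_3(\wt\cala_2)=24$. If $\Gamma$ is one of $\cala_3$, $\cald_4$, $\wt\cala_3$, and $\wt\cald_4$, and has $v$ vertices, then $e_3(\Gamma)=6$ and $e_4(\Gamma)=6(2^{v+1}-4)$.
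\end{lemma}
\begin{proof}
In each case the generators are conjugate, so an epimorphism onto a symmetric group sends them to odd permutations of a single cycle type. Any two transpositions of $\sym(3)$ satisfy the Artin relation of length $3$. This gives $e_3(\wt\cala_2)=3^3-3$.

The other four diagrams are complete bipartite graphs. Commuting transpositions of $\sym(3)$ are equal, so an epimorphism onto $\sym(3)$ is constant on each side, and $e_3=6$. Under $\sym(4)\to\sym(3)$ each transposition lifts to two transpositions and to two $4$-cycles. Two lifts of the same cycle type commute if they lie over the same transposition, and satisfy the Artin relation of length $3$ otherwise. So each of the six epimorphisms has $2^{v+1}$ lifts. All are surjective, except for the four whose values on $S$ are just two transpositions.
\end{proof}

\begin{lemma}\label{lem:small}
The invariants $e_3$ and $h$ take the following values.
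\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c||c|c|c|c||c|c|c|}
\hline
$\Gamma$ & $\wt\calb_3$ & $\wt\calb_4$ & $\wt\calf_4$ & $\wt\calg_2$ & $\wt\calc_2$ & $\wt\calc_3$ & $\wt\calc_4$\\ \hline
$e_3$ & $6$ & $6$ & $12$ & $12$ & $\geq24$ & $6$ & $6$\\ \hline
$h$ & $\geq2$ & $1$ & $1$ & $\geq2$ & & $\geq2$ & $1$\\ \hline
\end{tabular}
\end{center}
\end{lemma}
\begin{proof}
Two elements of $\sym(3)$ satisfy the Artin relation of length $3$ exactly when they are equal or are both transpositions. They satisfy the relation of length $4$ unless they are distinct transpositions, and the relation of length $6$ unless their orders are $2$ and $3$. For $\wt\calc_2$ we may therefore send the middle vertex to a transposition and the ends to any even permutations, not both trivial. This gives $24$ epimorphisms.

In the other six cases, delete the edges with even labels and call the resulting components \emph{pieces}. They correspond to the conjugacy classes of reflections. As in Lemma~\ref{lem:collapse}, a homomorphism to $\sym(3)$ is either constant on a piece or sends the ends of each of its edges to distinct transpositions. Call the piece \emph{active} if the homomorphism is not constant on it. Each piece with an edge is a star, so it can be active in exactly six ways. Any two pieces contain commuting generators, so an epimorphism has an active piece.

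Let $\Gamma$ be $\wt\calb_4$, $\wt\calc_4$, or $\wt\calf_4$. Every other piece contains a generator commuting with two adjacent vertices of the active piece. So every other piece is killed, and contributes $0$ to the sum in Lemma~\ref{lem:H1}. The active piece contributes $1$, and $\Hom_W(L,V)=0$ because $L$ has rank $4$. Hence $h=1$. There are two choices of active piece for $\wt\calf_4$ and one otherwise, which gives $e_3$.

Let $\Gamma$ be $\wt\calb_3$, $\wt\calc_3$, or $\wt\calg_2$. Only one piece has an edge. A generator $t$ outside it is adjacent to a vertex $b$ of this piece, and commutes with a neighbour $b'$ of $b$ in this piece. So $t$ is killed or has the same image as $b'$. The second option is available exactly when $m_{bt}=6$, which gives $e_3$. For $\wt\calg_2$ the second option sends both classes of reflections to transpositions, so $h\geq2$ by Lemma~\ref{lem:H1}. For $\wt\calb_3$ and $\wt\calc_3$, consider the action of $W$ on the three coordinate directions. A killed generator reverses one direction, so its centraliser fixes that direction and fixes a line in $V$. Again $h\geq2$.
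\end{proof}

\subsection{Spherical diagrams}

\begin{prop}\label{prop:spherical}
Similar spherical diagrams are isomorphic.
\end{prop}
\begin{proof}
Suppose that $\Gamma$ and $\Lambda$ are similar and not isomorphic. We use (S1) and Table~\ref{tab:X}.

Assume first that $X_\Gamma$ is finite. The orders $15$, $60$, $63$, and $120$ each occur for only one diagram. The order $72$ occurs only for $\cale_6$ and $\cala_8$, and this pair is excluded by Corollary~\ref{cor:degree} since $|W_{\cale_6}|=51840<9!$. The order $12$ occurs only for $\cala_3$ and $\cald_4$, which have different values of $e_4$. The two diagrams cannot both be dihedral. So we may assume that $\Gamma$ is classical of degree $n\geq5$, and that $\Lambda$ is dihedral or classical.

If $\Lambda=\cali_2(m)$, then $Y_\Lambda$ has a non-abelian dihedral quotient of order $2m\leq2n(n-1)<n!$, contrary to Corollary~\ref{cor:degree}. So $\Lambda$ is classical of degree $n$. The pair is then $\cala_{n-1}$ and $\cald_n$, with $n\geq6$ even. Let $Q=Y_{\cald_n}\cong(\Z/2)^{n-2}\rtimes\sym(n)$. The module $(\Z/2)^{n-2}$ is faithful and irreducible, so it is the unique minimal normal subgroup of $Q$ and is not central. Hence (S3) applies to $Q$. Identifying the two leaves of the fork gives an epimorphism $A_{\cald_n}\to A_{\cala_{n-1}}$, and so an injection of finite sets
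\[\Epi(A_{\cala_{n-1}},Q)\to\Epi(A_{\cald_n},Q).\]
Its image misses the canonical map $A_{\cald_n}\to Q$, which does not identify these leaves. This contradicts (S3).

Now assume that $X_\Gamma\cong\Z\oplus\Z/k$. The candidates are $\cali_2(2k)$, $\calb_k$ if $k\geq3$, and $\calf_4$ if $k=12$. The group $Y_{\cali_2(2k)}\cong\Z*\Z/k$ maps onto the non-abelian $p$-group $\Z/p\wr\Z/p$ for any prime $p$ dividing $k$. On the other hand, a nilpotent group with cyclic abelianisation is cyclic, so a nilpotent quotient of an Artin group identifies the ends of every edge labelled $3$. For $\calb_k$ and $\calf_4$ such a quotient is therefore abelian. By (S2), neither $\Gamma$ nor $\Lambda$ is dihedral. Finally $\calb_{12}$ is not similar to $\calf_4$, by Corollary~\ref{cor:degree}, because $Y_{\calf_4}$ maps onto $\sym(3)$.
\end{proof}

\subsection{Affine and free diagrams}

\begin{lemma}\label{lem:E}
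No two of $\wt\cale_6$, $\wt\cale_7$, and $\wt\cale_8$ are similar, and none is similar to a classical diagram.
\end{lemma}
\begin{proof}
The group $Y_{\wt\cale_k}$ maps onto $W_{\cale_k}$, and
\[|W_{\cale_6}|=2^7\cdot3^4\cdot5,\qquad |W_{\cale_7}|=2^{10}\cdot3^4\cdot5\cdot7,\qquad |W_{\cale_8}|=2^{14}\cdot3^5\cdot5^2\cdot7.\]
Since $\wt\cale_7$ contains $\cala_6$ and $\wt\cale_8$ contains $\cala_4\sqcup\cala_4$, the first claim follows from (S2) and Lemma~\ref{lem:collapse}(3).

Suppose $\wt\cale_k$ is similar to a classical diagram of degree $n$. That diagram contains $\cala_4\sqcup\cala_4$ if $n\geq10$, and $\cala_{10}$ if $n\geq11$. So the same argument gives $n\leq9$ for $k=6,7$, and $n\leq10$ for $k=8$. By (S2) there is an epimorphism $\varphi\colon A_{\wt\cale_k}\to\sym(n)$. It sends the generators to odd permutations of a single cycle type.

Both $\wt\cale_6$ and $\wt\cale_7$ contain $\cala_5\sqcup\cala_1$, and $\wt\cale_8$ contains $\cala_7\sqcup\cala_1$. By Lemma~\ref{lem:collapse}(2), the image of a generator has a centraliser of order at least $6!$ if $k=6,7$, and at least $8!$ if $k=8$. An odd permutation other than a transposition has a centraliser of order at most $480$ in $\sym(9)$, and at most $3840$ in $\sym(10)$; the maxima are attained by a $4$-cycle and by a product of five disjoint transpositions. So the generators map to transpositions.

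Let the branch vertex map to $(1\ 2)$. By Lemma~\ref{lem:collapse}(1), each of its three neighbours maps to a transposition moving exactly one of $1$ and $2$. Two of these neighbours, say $s$ and $s'$, have images moving a common point. They commute, so $\varphi(s)=\varphi(s')$. At most one arm of $\wt\cale_k$ has length one, so we may assume that $s$ has a further neighbour $t$. Then $t$ commutes with $s'$, and so $\varphi(t)=\varphi(s)$. This contradicts Lemma~\ref{lem:collapse}(1).
\end{proof}

\begin{lemma}\label{lem:AD}
For $n\geq5$ the diagrams $\wt\cala_{n-1}$ and $\wt\cald_n$ are not similar.
\end{lemma}
\begin{proof}
Let $V$ be the standard representation of $\sym(n)$, of dimension $n-1$. For the canonical epimorphism $A_{\wt\cala_{n-1}}\to\sym(n)$ we have $V\cong L\otimes\QQ$, and the centraliser of a transposition fixes a line in $V$. So $\dim H^1\geq2$ by Lemma~\ref{lem:H1}.

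Let $\varphi\colon A_{\wt\cald_n}\to\sym(n)$ be any epimorphism. By Lemma~\ref{lem:collapse} and Theorem~\ref{thm:kolay}, its restriction to a subdiagram $\cala_{n-1}$ is the standard map followed by an automorphism $\theta$. All generators are conjugate, so $\varphi$ factors through $W=W_{\wt\cald_n}$. Here $L$ has rank $n$, so $\Hom_W(L,V)=0$. There is one class of reflections, and the centraliser of an end vertex of $\cala_{n-1}$ has image containing $\theta(\sym(2)\times\sym(n-2))$. This subgroup fixes at most a line in $V$, because the permutation representation of $\sym(n)$ on two-element subsets is multiplicity-free. So $\dim H^1\leq1$, and (S3) fails.
\end{proof}

\subsection{Completing the proof}

\begin{thm}\label{thm:tame}
Similar tame diagrams are isomorphic.
\end{thm}
\begin{proof}
Let $\Gamma$ and $\Lambda$ be similar and tame. If $X_\Gamma$ has torsion, then both are spherical and Proposition~\ref{prop:spherical} applies. Otherwise each is affine or free.

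An affine diagram has all labels in $\{2,3,4,6\}$. In a finite $5$-group quotient of its Artin group, $st$ is a power of $(st)^{m_{st}}$, and so $s$ and $t$ commute. A non-abelian free group has non-abelian $5$-group quotients. So by (S2), if one diagram is free then both are, and they are isomorphic by (S1).

Suppose both are affine and $X_\Gamma\cong\Z$. By Lemma~\ref{lem:E} we may assume that both are classical. If one has degree at least $5$, we conclude by Corollary~\ref{cor:degree} and Lemma~\ref{lem:AD}. The remaining diagrams $\wt\cala_2$, $\wt\cala_3$, and $\wt\cald_4$ are distinguished by Lemma~\ref{lem:bipartite}.

Finally, suppose both are affine and $X_\Gamma$ is $\Z^2$ or $\Z^3$. The Coxeter groups of $\wt\calf_4$, $\wt\calg_2$, and $\wt\calc_2$ have non-abelian quotients of order at most $8$. So if one diagram is classical of degree $n\geq5$, then so is the other by Corollary~\ref{cor:degree}, and they are isomorphic by (S1). The remaining seven diagrams are distinguished by (S1) and Lemma~\ref{lem:small}.
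\end{proof}

\section{Profinite rigidity and the isomorphism problem}\label{sec:rigidity}

We now assemble the results of the last two sections.

\begin{proof}[Proof of Theorem~B]
Part (1) is contained in Proposition~\ref{prop:pairing}. Part (2) follows from that proposition and Theorem~\ref{thm:tame}. Since $\wh A_\Gamma=\wh A_{\Gamma_\tame}\times\wh A_{\Gamma_\wild}$, and likewise for $\Lambda$, part (3) follows from (2) and Lemma~\ref{lem:cancel}.
\end{proof}

\begin{proof}[Proof of Theorem~A]
Clearly (1) implies (2), and (2) implies (3). Assume (3). We have $\Gamma=\Gamma_\tame\cong\Lambda_\tame$ by Theorem~B(2), and $\Lambda$ has no further components by Theorem~B(1).
\end{proof}

\begin{corollary}\label{cor:raag}
Let $\Gamma$ be a Coxeter diagram each of whose components is spherical, affine, or right-angled, and let $\Lambda$ be any Coxeter diagram. If $\wh A_\Gamma\cong\wh A_\Lambda$, then $\Gamma\cong\Lambda$.
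\end{corollary}
\begin{proof}
Liu \cite[Theorem~1.1]{Liu} proved this when $\Gamma$ is right-angled. By Theorem~B(3), that case gives $\Gamma_\wild\cong\Lambda_\wild$. By Theorem~B(2) we also have $\Gamma_\tame\cong\Lambda_\tame$.
\end{proof}

\end{document}
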